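\documentclass[reqno]{amsart}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathscr{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The Inverse Sum Set Theorem for Fusion Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

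\begin{abstract}
We prove a Freiman type structure theorem for sets of small doubling in an arbitrary unitary fusion category, with constants independent of the category. Such a set is controlled by a ball of a metric which is doubling at all smaller scales. A small ball is built from a fusion subcategory, a normal subcategory which locally has the fusion rules of a compact Lie group, and an approximate subgroup of an ordinary group. This extends the exact inverse sum set theorem of Jiang, Liu and Wu for quantum doubles to every doubling constant. We deduce a product theorem for simple fusion categories and a Freiman--Ruzsa theorem for categories of bounded exponent.
\end{abstract}
\maketitle

\textbf{Keywords:} Subfactors, Fourier analysis, fusion categories, sum sets, approximate groups

\section{Introduction}
Freiman proved that a finite set of integers with $|A+A|\leq K|A|$ is dense in a progression of bounded rank, see \cite{TaoVu}. Green and Ruzsa extended this to abelian groups \cite{GR}. Following Hrushovski \cite{Hru}, Breuillard, Green and Tao solved the inverse sum set problem for all groups: small doubling comes from finite subgroups and nilpotent groups \cite{BGT}.

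Jiang, Liu and Wu brought sum sets into the Fourier analysis of subfactors \cite{JLW}. For 2-box projections they proved the estimate $\mathcal S(p*q)\geq tr_2(p)$, where $\mathcal S$ is the trace of the range projection, and they described the case of equality by biprojections. This is the case $K=1$ of the inverse problem. We treat every $K$ for the quantum double subfactors, that is, for unitary fusion categories.

Let $\C$ be a unitary fusion category, $I$ its set of simple objects and $d_x$ the dimension of $x$. Subsets of $I$ are always non-empty. For $A,B\subset I$, put
$$|A|=\sum_{x\in A}d_x^2,\qquad \overline A=\{\bar x: x\in A\},\qquad AB=\{z\in I: z\subset x\ot y \text{ for some } x\in A,\ y\in B\}.$$
In the quantum double, $|A|=tr_2(1_A)$ and $|AB|=\mathcal S(1_A*1_B)$. We identify a fusion subcategory with its set of simple objects. These sets correspond to the biprojections.

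Our hypothesis is $|\overline AA|\leq K|A|$, where $K\geq2$. By Lemma \ref{ruzsa}, it follows with $K^2$ in place of $K$ from $|AA|\leq K|A|$, or from $|BA|\leq K|A|^{1/2}|B|^{1/2}$ for any $B$.

\begin{definition}
A set $P$ $M$-controls $A$ if $|P|\leq M|A|$ and $|PsA|\leq M|P|$ for some $s\in I$. A length function is a map $\ell:I\to[0,\infty)$ with $\ell(\one)=0$, $\ell(\bar x)=\ell(x)$, and $\ell(z)\leq\ell(x)+\ell(y)$ for $z\subset x\ot y$. Its balls are $P_r=\{\ell\leq r\}$.
\end{definition}

If $P$ $M$-controls $A$, then $A$ is covered by $M$ shifts $\bar s\overline PPt$, and $|\overline AA|\leq M^3|A|$, see Lemma \ref{ruzsa}. Thus the following theorem characterizes small doubling.

\begin{theorem}[\S\ref{Sec:Extremal}]\label{main1}
Suppose $\C$ is a unitary fusion category and $|\overline AA|\leq K|A|$. Then there is a length function such that, with $M=\exp(K^{O(1)})$, the ball $P_1$ $M$-controls $A$ and
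$$|P_r|\leq M|P_{r/2}|\qquad\text{for all } 0<r\leq1 .$$
\end{theorem}

The balls descend in bounded steps to the fusion subcategory $P_0$. Nilpotent groups cannot account for all that happens on the way. In $SU(2)_k$, the first $n$ objects form a set with $|\overline AA|\leq8|A|$ for every $n\leq k/2$. Our main theorem says that compact Lie groups are the only new source of small doubling.

The \emph{depth} of a simple object with respect to an object $V$ is the least $j$ such that it occurs in $(V\oplus\overline V)^{\ot j}$. Two categories with chosen objects \emph{agree up to depth $R$} if there is a bijection between their simple objects of depth at most $R$ which preserves the fusion coefficients and the multiplicities in the chosen objects, and changes dimensions by at most $1/R$.

\begin{theorem}[Inverse sum set theorem, \S\ref{Sec:Inverse}]\label{main2}
For all $K$ and $R$ there is $M$ with the following property. Suppose $\C$ is a unitary fusion category and $|\overline AA|\leq K|A|$. Then $A$ is $M$-controlled by a set $P=\overline P$ with $|P^3|\leq M|P|$, and the fusion subcategory $D$ generated by $P$ has fusion subcategories $F$ and $N$ such that:
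\begin{itemize}
\item[(1)] $F\subset P$.
\item[(2)] $xN=Nx$ for all $x\in D$, and $N$ is generated by an object $V$ of dimension $K^{O(1)}$. The pair $(N,V)$ agrees up to depth $R$ with $(\Rep G,V_0)$, for a compact Lie group $G$ and a faithful representation $V_0$. The objects of $N$ of depth at most $R$ lie in $P$.
\item[(3)] For $E=NF$, the hypergroup $E\backslash D/E$ is isomorphic to $H\backslash\Gamma/H$, for finite groups $H\leq\Gamma$. There are subgroups $\Gamma_0\lhd\Gamma_1\leq\Gamma$ such that $[\Gamma:\Gamma_1]\leq M$, the group $\Gamma_1/\Gamma_0$ is nilpotent of rank and step at most $M$, and $\#\Gamma_0\leq M\#\widetilde P$. Here $\widetilde P\subset\Gamma$ corresponds to $EPE$.
\end{itemize}
\end{theorem}

We call $\C$ simple if it has no non-trivial proper fusion subcategory.

\begin{theorem}[Product theorem, \S\ref{Sec:App}]\label{main3}
For all $K$ and $R$ there is $M$ with the following property. Suppose $\C$ is a simple unitary fusion category, $M\leq|A|\leq|I|/M$ and $|\overline AA|\leq K|A|$. Then one of the following holds:
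\begin{itemize}
\item[(1)] $I$ is a group of prime order;
\item[(2)] for some generating object, $\C$ agrees up to depth $R$ with $(\Rep G,\mathfrak g)$, where $G$ is a compact connected simple Lie group of adjoint type and of dimension $K^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{theorem}[\S\ref{Sec:App}]\label{main4}
For all $K$ and $e$ there is $M$ with the following property. Suppose $\C$ is a unitary fusion category of Frobenius--Schur exponent $e$ and $|\overline AA|\leq K|A|$. Then there is a fusion subcategory $D'$ such that $|D'A|\leq M|A|$ and $A$ is covered by $M$ cosets $D'a$.
\end{theorem}

Beyond groups, the closest results known to us are the exact theorem of \cite{JLW} and the growth estimates of Larsen, Shalev and Tiep for representations of finite simple groups of Lie type \cite{LST}. We know of no earlier structure theorem for general $K$, even for modular categories. For groups we claim nothing new, and we use \cite{BGT} in the last step of the proof. See \cite{Gup,Con} for recent quantitative work on groups.

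The main difficulty is that $I$ has no points which can be translated or counted, so the pigeonhole principle is unavailable. We replace it by a Gaussian inequality, which comes from the braiding of the Drinfeld center. We apply the inequality to a metric obtained from a nonlinear convolution equation. The same equation produces a tangent object of bounded dimension, and we prove that its braiding is asymptotically symmetric.

Here is the plan. In \S\ref{Sec:Prelim}, we set up the Fourier analysis. In \S\ref{Sec:Sumset}, we prove sum set estimates. In \S\ref{Sec:Gauss}, we prove the Gaussian inequality. In \S\ref{Sec:Extremal}, we solve the convolution equation and prove Theorem \ref{main1}. In \S\ref{Sec:Lie}, we construct the Lie group. In \S\ref{Sec:Inverse}, we prove Theorem \ref{main2}. In \S\ref{Sec:Remarks}, we give the applications and some questions.

\section{Preliminaries}\label{Sec:Prelim}
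\subsection{The quantum double}
We refer to \cite{Izu,Mug} and \cite[\S3]{NY} for this material. We take $\C$ strict. We write $\Tr$ for the spherical trace, $\tr$ for its normalization, and $\iota_w:\one\to w\ot\bar w$ for the standard duality morphism, so that $\iota_w^*\iota_w=d_w$. A non-zero projection has trace at least $1$.

Functions on $I$ are real valued, their norms refer to the measure $|\cdot|$, and $\check f(x)=f(\bar x)$. Their convolution is
$$(f*g)(z)=\sum_{x,y}f(x)g(y)\frac{d_xd_y}{d_z}N_{xy}^z .$$
We denote by $f_X\in\End(X)$ the operator which equals $f(x)$ on the $x$-isotypic part of $X$.

An object $Y$ of the center $\ZZ(\C)$ has a unitary half-braiding $\sigma_X:X\ot Y\to Y\ot X$. We call the morphisms of $\ZZ(\C)$ \emph{central}. For any morphism $m:Y\to Y'$ of $\C$ between such objects, its \emph{translate} is
$$m^X=\sigma_X(1\ot m)\sigma_X^*:Y\ot X\to Y'\ot X .$$
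Translation respects compositions, adjoints and partial traces over a left factor, and $(1_Y\ot m)^X=1_Y\ot m^X$. We often abbreviate $m\ot1_X$ to $m$. We say that $m$ is \emph{$F$-equivariant} if $m^x=m$ for all $x\in F$. A \emph{vector} is a morphism $\zeta:\one\to Y$ of $\C$. The braiding $c=\sigma_Y\in\End(Y\ot Y)$ is central. By naturality,
\begin{equation}\label{nat}
c(m\ot1)=(1\ot m)c\quad\text{for all }m\in\End_\C(Y),\qquad c(\zeta\ot1)=1\ot\zeta .
\end{equation}

The canonical algebra $Z=\bigoplus_{w\in I}w\ot\bar w$ is a commutative algebra in $\ZZ(\C)$ with trivial twist. Let $\mu$ be its multiplication and $Z_P=\bigoplus_{w\in P}w\ot\bar w$. A function $f$ gives an operator $\Pi_f=\bigoplus_w f(w)$ on $Z$ and a vector $\hat f=\sum_wd_w^{1/2}f(w)\iota_w$ of norm $\|f\|_2$. The formula for the half-braiding of $Z$ in \cite[\S3.2]{NY} gives
\begin{gather}
\sigma_X^*(\Pi_f\ot1)\sigma_X=\bigoplus_wf_{X\ot w}\ot1_{\bar w},\label{Pi}\\
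\sigma_X^*(\hat f\ot1)=\sum_wd_w^{1/2}(f_{X\ot w}\ot1)(1_X\ot\iota_w),\qquad
\hat f^X=\sum_wd_w^{1/2}(1\ot\check f_{\bar w\ot X})(\iota_w\ot1_X).\label{hat}
\end{gather}
It follows that $\hat f^*\hat g^X=(f*\check g)_X$. Applying this to $X\ot X'$, we obtain
\begin{equation}\label{slide}
(f*g)_{X\ot X'}=\sum_wd_w(1\ot\iota_w^*\ot1)(f_{X\ot w}\ot g_{\bar w\ot X'})(1\ot\iota_w\ot1).
\end{equation}

By Frobenius reciprocity, each $\phi\in\Hom_\C(Y,Y')$ equals $\pi(1\ot\hat\delta_\one)$ for a unique central $\pi:Y\ot Z\to Y'$. Since $\hat\delta_x=d_x(1\ot\Tr_x)\hat\delta_\one^x$, we have, for a fusion subcategory $F$,
\begin{equation}\label{frob}
\pi(1\ot\hat1_F)=|F|\,\phi\qquad\text{if $\phi$ is $F$-equivariant}.
\end{equation}
For a vector $\zeta$, we write $\Theta_\zeta:Z\to Y$ for the corresponding central morphism. On $w\ot\bar w$ it equals $d_w^{1/2}(1\ot\iota_w^*)(\zeta^w\ot1)$. The operators $T_\eta=\Theta_{\hat\eta}$ span $\End_{\ZZ(\C)}(Z)$ and satisfy
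\begin{equation}\label{HS}
T_\eta\hat f=\widehat{f*\eta},\quad T_\eta^*=T_{\check\eta},\quad\|T_\eta\|\leq\|\eta\|_1,\quad \Tr(\Pi_\chi T_\eta^*T_\eta\Pi_\chi)=\|\chi\|_2^2\|\eta\|_2^2 .
\end{equation}

The string Fourier transform $\F:\bigoplus_{x,y}\End(\bar y\ot x)\to\End_\C(Z)$ is $(d_xd_y)^{1/2}$ times the one-string rotation $\End(\bar y\ot x)\to\Hom(x\ot\bar x,y\ot\bar y)$. It satisfies
\begin{equation}\label{SFT}
\F(kk')=\mu(\F(k')\ot\F(k))\mu^*,\qquad\F(f(y)g(x))=\hat f\hat g^*,\qquad\F(f_{\bar y\ot x})=T_{\check f}.
\end{equation}

\subsection{Length functions of vectors}
A \emph{real vector} is a finite direct sum of vectors $\hat f$ and possibly of a vector in the unit object. For a real vector $\zeta$ in $Y$, define $\varphi$, $b$ and $\ell=\ell_\zeta$ by
$$\varphi_X=\zeta^*\zeta^X,\qquad b_X=\zeta^X-\zeta,\qquad(\ell^2)_X=b_X^*b_X=2\|\zeta\|^2-2\varphi_X .$$
The function $\varphi$ is real and symmetric. The map $b$ is a cocycle, as in \cite{PSV}:
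$$b_{X\ot X'}=b_X\ot1+(\sigma_X\ot1)(1\ot b_{X'}).$$
The norm $\ell(X):=\|b_X\|$ is the largest length of a simple subobject of $X$. Hence $\ell$ is a length function. By \eqref{hat},
\begin{equation}\label{dirichlet}
\ell_{\hat f}(x)^2=\sum_{w,z}\frac{d_wd_z}{d_x}N_{xw}^z\,|f(z)-f(w)|^2 .
\end{equation}
Moreover $(f*\check g)_{x\ot w}-(f*\check g)(w)=-(b_x^*\sigma_x\ot1)(1\ot\hat g^w)$, where $b$ is the cocycle of $\hat f$. Therefore
\begin{equation}\label{lip}
|(f*g)(z)-(f*g)(w)|\leq\ell_{\hat f}(x)\|g\|_2\qquad\text{whenever }z\subset x\ot w .
\end{equation}

For $x,y\in I$, consider the morphisms $u=1_{\bar y}\ot\zeta^x$ and $v=\sigma_{\bar y}^*(\zeta\ot1)\ot1_x$ from $\bar y\ot x$ to $\bar y\ot Y\ot x$. Let a positive $Q\in\End_\C(Y)$ act on the middle factor. Put $q=v^*Qu$, and let $a(x)$ be the scalar $(\zeta^x)^*Q\zeta^x$. Rotating the $y$-string gives $v^*Qv=a(y)$ and $\F(q)=\Theta_\zeta^*Q\Theta_\zeta$. We define
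\begin{equation}\label{Delta}
\Delta^Q=(u-v)^*Q(u-v)=a(x)+a(y)-q-q^*\in\End(\bar y\ot x).
\end{equation}
Since $(\sigma_{\bar y}\ot1)(u-v)=b_{\bar y\ot x}$, we have $\Delta^1=(\ell^2)_{\bar y\ot x}$. For a group, $\Delta^Q=\|Q^{1/2}(x\zeta-y\zeta)\|^2$.

\subsection{Previous results}
A $K$-approximate group is a finite symmetric set containing the identity whose square is covered by $K$ of its left translates.

\begin{theorem}[{\cite[Theorem 1.6]{BGT}}]\label{BGT}
Let $X$ be a $K$-approximate subgroup of a group. Then there are subgroups $\Gamma_0\lhd\Gamma_1$ such that $X$ is covered by $O_K(1)$ left cosets of $\Gamma_1$, $\Gamma_0\subset X^4$, and $\Gamma_1/\Gamma_0$ is nilpotent of rank and step $O_K(1)$.
\end{theorem}

\begin{theorem}[\cite{DR}]\label{DR}
A rigid $C^*$-tensor category with simple unit and a unitary symmetric braiding is equivalent, as a $C^*$-tensor category, to $\Rep G$ for a compact group $G$. If the twist is trivial, the equivalence can be chosen braided.
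\end{theorem}

\section{Sum Set Estimates}\label{Sec:Sumset}
Every term of \eqref{slide} is positive when $f,g\geq0$. This lets us adapt arguments of Ruzsa \cite{TaoVu} and Tao \cite{Tao}.

\begin{lemma}\label{ruzsa}
Suppose $\C$ is a unitary fusion category.
\begin{itemize}
\item[(1)] If $f\geq0$ and $z\in xB$, then $(f*1_{AB})(z)\geq(f*1_A)(x)$.
\item[(2)] $|A_1A_3||A_2|\leq|A_1\overline{A_2}||A_2A_3|$. In particular $|AB|\geq\max\{|A|,|B|\}$, as in \cite{JLW}.
\item[(3)] If $P$ $M$-controls $A$, then $|\overline AA|\leq M^3|A|$ and $A$ is covered by $M$ sets $\bar s\overline PPt$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) In \eqref{slide}, take $X=x$ and $X'\in B$, and keep only the terms with $\bar w\in A$.

(2) By (1), $1_{A_1\overline{A_2}}*1_{A_2A_3}\geq|A_2|$ on $A_1A_3$. Now take the $1$-norm.

(3) By (2), $|\overline AA|\leq|\overline A\bar ssA|\leq|PsA|^2/|P|$. Choose a maximal family of $t\in sA$ with disjoint sets $Pt$. It has at most $M$ members, and the sets $\overline PPt$ cover $sA$.
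\end{proof}

\begin{lemma}\label{tao}
Suppose $|\overline AA|\leq K|A|$, and let $L=128K^{14}$. Then there is a set $S=\overline S\ni\one$ with $|A|/2K\leq|S|\leq2K|A|$ and $|S^6A|\leq L|S|$.
\end{lemma}
\begin{proof}
Let $f=1_A*1_{\overline A}$, $\theta=|A|/2K$ and $S=\{f\geq\theta\}$. We have $f\leq f(\one)=|A|$ and $\|f\|_1=|A|^2$. Evaluation at $\one$ is a trace for the convolution, so $\|f\|_2^2=\|1_{\overline A}*1_A\|_2^2\geq|A|^3/K$. This gives both bounds on $|S|$.

We claim that the $(j+1)$-fold convolution power of $1_{\overline AA}$ is at least $\theta^j$ on $\overline AS^jA$. This is clear for $j=0$. For the inductive step, use \eqref{slide} with $X\in\overline AS^j$ and $X'=y\ot x$, where $y\in S$ and $x\in A$. Keep the terms with $w\in A$. Since $(1_{\overline AA})_{\bar w\ot y\ot x}\geq(1_{\overline A})_{\bar w\ot y}\ot1$, their sum is at least $\theta^jf(y)\geq\theta^{j+1}$. Taking $1$-norms, we get $|\overline AS^6A|\leq64K^{13}|A|\leq L|S|$.
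\end{proof}

\section{A Gaussian Inequality}\label{Sec:Gauss}
On $\mathbb R^d$ the kernel $(d-t|x-y|^2)e^{-t|x-y|^2/2}$ is positive definite. In this section we prove an analogue for fusion categories. The proof symmetrizes tensor powers, as in the absolute bound for spherical codes \cite{DGS}, with the braid group in place of the symmetric group.

\begin{theorem}\label{gauss}
Suppose $\zeta$ is a real vector in $Y$ and $Q\in\End_\C(Y)$ is positive. Let $x,y$ be independent random elements of $I$ with the same law. Then for $t>0$,
$$t\,\E\tr\big(\Delta^Qe^{-t\ell^2/2}\big)\leq\Tr(Q)\,\E\tr\big(e^{-t\ell^2/2}\big),$$
where $\ell=\ell_\zeta$ and all operators act on $\bar y\ot x$.
\end{theorem}
\begin{proof}
First let $\|\zeta\|=1$ and $n\geq1$. Define $\upsilon:\one\to Y^{\ot n}$ and $\Phi,\Psi:Y\to Y^{\ot(n+1)}$ by
$$\upsilon=\E(1\ot\tr_x)(\zeta^{\ot n})^x,\qquad\Phi=1_Y\ot\upsilon,\qquad\Psi=\E(1\ot\tr_x)(\zeta^{\ot(n+1)}\zeta^*)^x .$$
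We use the positive form $\langle\Phi,\Psi\rangle=\Tr(Q\Psi^*\Phi)$. Let $c_1,\dots,c_n$ be the braid generators on $Y^{\ot(n+1)}$. They are central, and $c(\zeta\ot\zeta)=\zeta\ot\zeta$ by \eqref{nat}. So they all fix $\Psi$, and $c_2,\dots,c_n$ fix $\Phi$.

Put $g_0=1$, $g_j=c_j\cdots c_1$ and $\Phi'=\frac1{n+1}\sum_{j=0}^ng_j\Phi$. The braid relations give $c_kg_j=g_jc_{k+1}$ for $k<j$. Hence $\langle g_j\Phi,g_i\Phi\rangle=\langle g_j\Phi,\Phi\rangle=\langle c_1\Phi,\Phi\rangle$ for $i<j$. Expanding $\langle\Phi'-\Psi,\Phi'-\Psi\rangle\geq0$, we obtain
\begin{equation}\label{CS}
2\re\langle\Phi,\Psi\rangle\leq\frac{\langle\Phi,\Phi\rangle+n\re\langle c_1\Phi,\Phi\rangle}{n+1}+\langle\Psi,\Psi\rangle .
\end{equation}
The twist $(\Tr\ot1)(c)$ of $Y$ is trivial. By \eqref{nat}, $(\Tr\ot1)(c(Q\ot1))=Q$, so $\langle c_1\Phi,\Phi\rangle=\upsilon^*(Q\ot1)\upsilon$.

Each term is now a diagram on the sphere with an $x$-loop and a $y$-loop joined by parallel $Y$-strings, and is therefore a trace over $\bar y\ot x$. A plain string between the loops contributes $\varphi_{\bar y\ot x}$. The string carrying $Q$ contributes $q$ if it runs from the $x$-loop to the $y$-loop, and $q^*$ in the opposite direction. It contributes $a(y)$ if both ends are in the $y$-loop, and $\Tr(Q)$ if it is closed. Thus
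\begin{align*}
\langle\Phi,\Phi\rangle&=\Tr(Q)\,\E\tr(\varphi^n),&\langle c_1\Phi,\Phi\rangle&=\E\tr(q\varphi^{n-1}),\\
\langle\Phi,\Psi\rangle&=\E\,a(y)\tr(\varphi^n),&\langle\Psi,\Psi\rangle&=\E\tr(q^*\varphi^{n+1}).
\end{align*}
The number $\tr(\varphi^n)$ is symmetric in $x$ and $y$. Subtract $2\re\E\tr(q\varphi^n)$ from both sides of \eqref{CS}. By \eqref{Delta},
\begin{equation}\label{power}
\E\tr(\Delta^Q\varphi^n)\leq\frac{\Tr(Q)}{n+1}\E\tr(\varphi^n)+\re\E\tr\Big(q\varphi^{n-1}\Big((1-\varphi)^2-\frac1{n+1}\Big)\Big).
\end{equation}
For general $\zeta$, apply \eqref{power} to the unit vector $(1-t\|\zeta\|^2/n)^{1/2}\oplus(t/n)^{1/2}\zeta$ in $\one\oplus Y$ and to $0\oplus Q$. Then $\varphi$ becomes $1-t\ell^2/2n$, while $\Delta^Q$ and $q$ are multiplied by $t/n$. Multiply by $n$ and let $n\to\infty$.
\end{proof}

The next result is our substitute for the pigeonhole principle.

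\begin{corollary}\label{pigeon}
Let $\Lambda\subset I$, $d\geq\max\{1,\Tr(Q)\}$ and $0<\rho\leq r$. Suppose that $\ell\leq2r$ and $\ell^2\leq\Delta^Q+\rho^2/4$ on $\bar y\ot x$, for all $x,y\in\Lambda$. Then
$$|\{\ell\leq\rho\}|\geq e^{-7dr^2/\rho^2}|\Lambda| .$$
\end{corollary}
\begin{proof}
Choose $x\in\Lambda$ with probability $d_x^2/|\Lambda|$, and let $\psi(t)=\E\tr(e^{-t\ell^2/2})$. Theorem \ref{gauss} gives $-2\psi'\leq(d/t+\rho^2/4)\psi$. At $t_0=d/r^2$ we have $\psi(t_0)\geq e^{-2d}$. Put $\lambda=r^2/\rho^2$ and $t=16\lambda^2t_0$, so that $t\rho^2=16d\lambda$. Then
$$\psi(t)\geq e^{-2d}(4\lambda)^{-d}e^{-2d\lambda}\geq e^{-6d\lambda}.$$
On the other hand, $\psi(t)$ is the integral of $e^{-t\ell^2/2}$ against the probability density $|\Lambda|^{-2}1_{\overline\Lambda}*1_\Lambda$, which is at most $|\Lambda|^{-1}$. So $\psi(t)\leq|\{\ell\leq\rho\}|/|\Lambda|+e^{-8d\lambda}$.
\end{proof}

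\section{A Convolution Equation}\label{Sec:Extremal}
We now construct a vector whose length function is dominated by $\Delta^Q$, with $\Tr(Q)$ bounded and no additive error. That domination by a compact operator forces finite dimension is a familiar idea from the theory of attractors \cite{Tem} and from Kleiner's proof of Gromov's theorem \cite{Kle}.

\begin{notation}
Suppose $|\overline AA|\leq K|A|$. Take $S$ and $L$ from Lemma \ref{tao}, and put
$$n=|S|,\qquad\eta=\frac1n1_{S^2},\qquad d=200L^2,\qquad r_0=\frac1{10\sqrt L}.$$
Note that $\|\eta\|_1\leq L$ and $\|\eta\|_2^2\leq L/n$.
\end{notation}

\begin{proposition}\label{extremal}
There are $\alpha\geq0.9$ and a function $\xi$ with $0\leq\xi\leq1$ and $\|\xi\|_1=n$ such that
$$\xi=10(g-\alpha)_+,\qquad\text{where } g=\xi*\eta .$$
Its support $\Sigma$ satisfies $\overline\Sigma\Sigma\subset S^4$. The set $U=\{g\geq0.7\}$ satisfies $|UB|\leq2|S^2B|$ for every $B$.
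\end{proposition}
\begin{proof}
Let $\xi$ maximize $J(\xi)=\langle\xi*\eta,\xi\rangle-\frac1{10}\|\xi\|_2^2$ on the simplex $\{\xi\geq0,\ \|\xi\|_1=n\}$. Since $1_S*\eta=1$ on $S$, we have $J(\xi)\geq J(1_S)=0.9n$. The first order condition gives $\alpha$ such that $g-\xi/10\leq\alpha$, with equality on $\Sigma$. This is the required equation, and $\alpha=J(\xi)/n\geq0.9$. As $g\leq\|\xi\|_1\|\eta\|_\infty=1$, we get $\xi\leq1$.

Let $y,y'\in\Sigma$, and expand $(1_{S^2}*1_{S^2})_{\bar y\ot y'}$ by \eqref{slide}. Multiply the term indexed by $w$ by $\xi(w)\leq1$, and use the inequality $p\ot p'\geq p\ot1+1\ot p'-1$ for projections. We obtain
$$(1_{S^2}*1_{S^2})_{\bar y\ot y'}\geq n(g(y)+g(y')-1)>0 .$$
Hence $\bar yy'\subset S^4$. Finally, $\xi*1_{S^2B}\geq0.7n$ on $UB$ by Lemma \ref{ruzsa}(1), and this function has $1$-norm $n|S^2B|$.
\end{proof}

Let $\zeta_0=n^{-1/2}\hat\xi$ and $\ell_0=\ell_{\zeta_0}$, so that $\ell_0\leq2$. Fix $s\in\Sigma$.

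\begin{lemma}\label{squeeze}
Let $\|\chi\|_2^2\leq2Ln$ and $Q_\chi=100\,\Pi_\chi T_\eta^2\Pi_\chi$. Then $\Tr(Q_\chi)\leq d$. If $\chi=1$ on $x\Sigma\cup y\Sigma$, then $\ell_0^2\leq\Delta^{Q_\chi}$ on $\bar y\ot x$.
\end{lemma}
\begin{proof}
The trace is given by \eqref{HS}. By Proposition \ref{extremal} and \eqref{dirichlet}, $\ell_{\hat\xi}\leq10\ell_{\hat g}$. Since $\hat g=T_\eta\hat\xi$ and $T_\eta$ is central, this says that $\ell_0^2\leq100(u-v)^*T_\eta^2(u-v)$. By \eqref{hat}, $\Pi_\chi u=u$ and $\Pi_\chi v=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \eqref{lip},
\begin{equation}\label{glip}
|g(z)-g(w)|\leq\sqrt L\,\ell_0(x)\qquad\text{for } z\subset x\ot w .
\end{equation}
So $g\geq0.8$ on $x\Sigma$ whenever $\ell_0(x)\leq r_0$. In particular,
\begin{equation}\label{upper}
|\{\ell_0\leq r_0\}\,sA|\leq|UA|\leq2Ln .
\end{equation}
Let $\chi_0=\min\{1,10(g-0.7)_+\}$, which is supported on $U$. Lemma \ref{squeeze} applies to $\chi_0$ and all $x,y\in\{\ell_0\leq r_0\}$. By Corollary \ref{pigeon},
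$$|\{\ell_0\leq r/2\}|\geq e^{-28d}|\{\ell_0\leq r\}|\qquad\text{for }0<r\leq r_0 .$$
Next take $\Lambda=s\overline\Sigma$. Then $|\Lambda|\geq|\Sigma|\geq n$ and $\Lambda\Sigma\subset US^4$, where $|US^4|\leq2Ln$. Apply Lemma \ref{squeeze} to the indicator function of $US^4$, and Corollary \ref{pigeon} with $r=1$. We get $|\{\ell_0\leq r_0\}|\geq e^{-700dL}n$. Thus $\ell_0/r_0$ has the required properties.
\end{proof}

\section{Compact Lie Groups}\label{Sec:Lie}
As in \cite{Hru,BGT}, we now pass to a limit.

\begin{notation}\label{limit}
Fix $K$, a sequence of pairs $(\C,A)$ with $|\overline AA|\leq K|A|$, and a free ultrafilter. We suppress the index. Limits are taken along the ultrafilter, and assertions hold for almost all indices. Constants, including $C$, $\epsilon$, radii and those in $O(\cdot)$, may depend on the sequence but not on the index.
\end{notation}

We use a standard perturbation estimate. If a self-adjoint $m$ has no spectrum in an interval of length $\beta$, and $p$ is its spectral projection for one side of the interval, then
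\begin{equation}\label{gap}
\|p^x-p\|\leq\beta^{-1}\|m^x-m\| .
\end{equation}

Let $Q=Q_{\chi_0}$. By \eqref{Pi} and \eqref{glip}, $\|Q^x-Q\|=O(\ell_0(x))$. At most $4d$ eigenvalues of $Q$ are $\geq1/4$, so its spectrum has a gap of constant length in $[1/4,1/2]$. Let $p_0$ be the spectral projection above this gap. Then $\Tr(p_0)\leq4d$, $Q\leq dp_0+1/2$ and $\|p_0^x-p_0\|=O(\ell_0(x))$.

Let $F=\{\ell_0=0\}$. Choose an orthonormal basis $\zeta_1,\dots,\zeta_\nu$ of the $F$-equivariant vectors in the range of $p_0$; here $\nu\leq4d$. We can take it real, because $Q$ acts on vectors by a real matrix and $\hat f$ is $F$-equivariant exactly when $f$ is constant on the cosets $Fw$.

From now on, $\ell$, $b$, $\Delta$ and the balls $P_r$ refer to $\zeta=\zeta_0\oplus\dots\oplus\zeta_\nu$. Operators on $Z$ act diagonally on $Z^{\oplus(\nu+1)}$, and $b^i$ is the cocycle of $\zeta_i$. We have $\ell\geq\ell_0$ and $P_0=F$. The added vectors will give a second order estimate in the spirit of Gleason's lemmas, see \cite{BGT}.

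\begin{definition}
A projection $p\leq p_0$ is a chart if there are constants $C,\epsilon>0$ such that
$$\|p^x-p\|\leq C\ell(x)\quad\text{and}\quad\ell(x)\leq C\|pb_x\|\qquad\text{for all }x\in P_\epsilon .$$
\end{definition}

A chart is $F$-equivariant. Both inequalities extend to all objects $X$ with $\ell(X)\leq\epsilon$.

\begin{lemma}\label{balls}
The projection $p_0$ is a chart. For each constant $0<r\leq r_0$, we have $|P_r|\asymp|A|$, and $P_r$ $O(1)$-controls $A$.
\end{lemma}
\begin{proof}
Lemma \ref{squeeze} with $y=\one$ gives $\ell_0(x)^2\leq2d\|p_0b^0_x\|^2$ when $\ell_0(x)\leq r_0$. For $i\geq1$, $(1-p_0)b_x^i=(1-p_0)p_0^x\zeta_i^x=O(\ell_0(x))$. So $p_0$ is a chart.

If $\ell_0(x),\ell_0(y)\leq\rho$, the same estimate gives $(1-p_0)(u-v)=O(\rho)$ in the components $i\geq1$. In the component $i=0$ we have $\|u-v\|\leq2\rho$. Hence $\ell^2\leq\Delta^{p_0}+O(\rho^2)$ on $\bar y\ot x$. As $\ell$ is bounded, Corollary \ref{pigeon} gives $|\{\ell_0\leq\rho\}|=O(|P_r|)$ for a small constant $\rho$. The estimates in the proof of Theorem \ref{main1} complete the argument.
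\end{proof}

\begin{proposition}\label{symmetric}
There is a chart $p$ whose range $W$ satisfies $\ell(W)\to0$ and $(c^2-1)(p\ot p)\to0$.
\end{proposition}
\begin{proof}
\emph{Step 1.} The range of $p_0$ has at most $4d$ simple summands. Let $W$ be the sum of its isotypic parts whose length tends to $0$, let $p$ be the projection onto $W$, and let $h=\ell(W)$. The other summands have length at least a positive constant. For simple $w,w'$, a non-zero morphism $x\ot w\to w'\ot x$ exists only if
\begin{equation}\label{conj}
|\ell(w)-\ell(w')|\leq2\ell(x).
\end{equation}
So for small $\ell(x)$ we have $pb_x=p_0b_x$, and $\sigma_x$ does not connect $p$ with $p_0-p$. Hence $p$ is a chart.

Put $\gamma=c-c^*\in\End(Z\ot Z)$ and
$$\Omega=(\Tr\ot1)(\gamma^*\gamma(p\ot1))=(\Tr\ot1)((p\ot1)\gamma^*\gamma(p\ot1)).$$
This operator on $Z$ is positive, bounded and $F$-equivariant. We will cut $p$ down to the approximate kernel of $\Omega$. Let $x\in P_\epsilon$ and $\tau=h+\ell(x)$.

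We estimate partial traces as follows. They contract the trace norm. Also, a morphism which factors through simple objects of dimension at least $d_x/C$ has norm at most $C/d_x$ times its trace norm. Therefore
\begin{equation}\label{ptr}
\|(\Tr\ot1)m\|=O(\|m\|),
\end{equation}
provided the support of $m$ has dimension $O(d_x)$ and $(\Tr\ot1)m$ factors through such simple objects. Note that $x$ and the summands of $x\ot W$ and $W\ot x$ have dimension at least $d_x/4d$.

\emph{Step 2: $p\Omega b_x=O(\tau\ell(x))$.} Fix $i$. By \eqref{nat}, $\gamma(1\ot\zeta_i)=b_Z^i$, the value of the cocycle on the object $Z$. As $\|b^i_Zp\|\leq h$, we get $\Omega\zeta_i=O(h)$. Since $\gamma$ is central, $(b_Z^i)^x=\gamma(1\ot\zeta_i^x)$, and hence
$$(\Omega\zeta_i)^x-\Omega\zeta_i^x=(\Tr\ot1)\big(\gamma^*(b_Z^i)^x(p^x-p)\big).$$
By \eqref{conj}, the range of $\sigma_x^*(p^x-p)$ lies in $x\ot Z'$, where $Z'$ is the part of $Z$ of length at most $2\tau$. On $Z'$, the norm of $b^i_Z$ is at most $2\tau$. So $(b^i_Z)^x(p^x-p)=O(\tau\ell(x))$. By \eqref{ptr},
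$$(\Omega\zeta_i)^x-\Omega\zeta_i^x=O(\tau\ell(x)).$$
The vector $\kappa=p\Omega\zeta_i$ is $F$-equivariant, so it is a linear combination of $\zeta_1,\dots,\zeta_\nu$. Therefore $\|\kappa^x-\kappa\|\leq\|\kappa\|\ell(x)=O(h\ell(x))$. The claim follows from the identity
$$p\Omega b^i_x=(\kappa^x-\kappa)-(p^x-p)(\Omega\zeta_i)^x-p\big((\Omega\zeta_i)^x-\Omega\zeta_i^x\big).$$

\emph{Step 3: $[\Omega,p]=O(h)$.} The bound $\|p^W-p\|=O(h)$ gives $(p\ot1)c(p\ot1)=c(p\ot p)+O(h)$. By \eqref{nat},
$$(1\ot p)c^2(p\ot1)=c(p\ot1)c(p\ot1)=c^2(p\ot p)+O(h).$$
So $(p\ot1)c^2(p\ot1)$ and its adjoint commute with $1\ot p$ up to $O(h)$. Now use $\gamma^*\gamma=2-c^2-c^{-2}$ and take the partial trace over $W$. Together with Step 2, this gives $p\Omega p\,b_x=O(\tau\ell(x))$.

\emph{Step 4.} We have $p\Omega p=(\Tr\ot1)m$ with $m=(p\ot p)\gamma^*\gamma(p\ot p)$, and $m^x-m=O(\ell(x))$. By \eqref{ptr}, $(p\Omega p)^x-p\Omega p=O(\ell(x))$. Let $p'\leq p$ be the spectral projection of $p\Omega p+1-p$ for those eigenvalues which tend to $0$. The number of eigenvalues is bounded, so the others exceed a positive constant. By \eqref{gap}, $\|p'^x-p'\|=O(\ell(x))$. Moreover,
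$$\|(p-p')b_x\|=O(\|p\Omega p\,b_x\|)=O(\tau\ell(x)).$$
Thus $p'$ is a chart, with a smaller $\epsilon$. Finally $\|\gamma(p'\ot p')\|^2\leq\Tr(p'\Omega)\to0$.
\end{proof}

We fix this chart, and denote it by $p$ and its range by $W$. Note that $d_W\leq4d$.

\begin{proposition}\label{lie}
Let $V$ be a subobject of $W$, and $N$ the fusion subcategory it generates. Then there is a compact Lie group $G$ with a faithful representation $V_0$ such that $(N,V)$ agrees with $(\Rep G,V_0)$ up to any constant depth.
\end{proposition}
\begin{proof}
Let $\mathscr N$ be the following category. Its objects are the sequences of subobjects of a sum of $j$ copies of $(\one\oplus W\oplus\overline W)^{\ot j}$, with $j$ constant. Its morphisms are bounded sequences of morphisms modulo null sequences. All dimensions involved are bounded. So $\mathscr N$ is a rigid $C^*$-tensor category, its simple objects are the sequences of simple objects, and its multiplicities and dimensions are the limits of those in $\C$.

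Every $X\in\mathscr N$ has $\ell(X)\to0$, so $p^X-p\to0$. Thus $\sigma_X$ induces a unitary half-braiding on $W\in\mathscr N$. By Proposition \ref{symmetric}, the double braiding of $W$ with itself is trivial. So $W$ generates a symmetric rigid subcategory of the center of $\mathscr N$. Its braiding $c_{X,X'}$ is natural for all morphisms of $\mathscr N$ in the first variable. As $c_{X,X'}=c_{X',X}^{-1}$, the same holds in the second variable. The braiding therefore passes to subobjects and makes $\mathscr N$ symmetric. By Theorem \ref{DR}, $\mathscr N$ is the representation category of a compact group. Let $V_0$ correspond to $V$, and let $G$ be the image of this group in the unitary group of $V_0$.
\end{proof}

\section{The Inverse Sum Set Theorem}\label{Sec:Inverse}
In this section we turn the estimates into exact algebraic statements. We keep Notation \ref{limit}.

We have $\Delta^p=b_{\bar y\ot x}^*\,p^{\bar y}\,b_{\bar y\ot x}$ and $p^{\bar y}\geq p-C\ell(y)$. Since $p$ is a chart, there is a constant $\epsilon\leq r_0$ such that
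\begin{equation}\label{twopoint}
\ell^2\leq C'\Delta^p\quad\text{on }\bar y\ot x,\qquad\text{for all }x,y\in P_\epsilon .
\end{equation}
The subobjects $V_r=\sum_ip\Theta_{\zeta_i}(Z_{P_r})$ of $W$ increase with $r$, and $W$ has at most $4d$ summands. So we can fix a constant $r\leq\epsilon/2$ with $V_r=V_{2r}$. Let $V=V_r$. Let $N$ and $D_1$ be the fusion subcategories generated by $V$ and $P_r$. As $\ell(V)\to0$, we have $N\subset D_1$.

\begin{proposition}\label{normal}
We have $xN=Nx$ for all $x\in D_1$. All simple summands of $T_{1_F}(Z_{D_1})$ lie in $N$.
\end{proposition}
\begin{proof}
Let $\ZZ_F$ be the category of objects of $\C$ with a half-braiding with $F$. It is a fusion category \cite{GNN}. Since $FP_tF=P_t$, the objects $Z_{P_t}$, $O_t=T_{1_F}(Z_{P_t})$ and $V$ are subobjects of $Z$ in $\ZZ_F$. Let $\mathscr T\subset\ZZ_F$ be the fusion subcategory generated by $V$, and let $Y$ be the largest subobject of $Z$ in $\mathscr T$. Then $\mu(Y\ot Y)\subset Y$, and $Y$ contains every $F$-equivariant vector.

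We first show that $O_{2r}\subset Y$. Let $\mathfrak A$ be the set of $k\in\bigoplus_{x,y\in P_{2r}}\End(\bar y\ot x)$ such that the range of $\F(k)$ lies in $Y$. By \eqref{SFT}, it is a unital subalgebra. Take $a$ and $q$ from \eqref{Delta} with $Q=p$, and let $\Pi$ be the projection onto $Z_{P_{2r}}$. The function $a$ is constant on the cosets $Fw$, so the families $a(x)$ and $a(y)$ belong to $\mathfrak A$. So does $q$, because $\F(q)=\Pi\Theta_\zeta^*p\Theta_\zeta\Pi$ factors equivariantly through copies of $V_{2r}=V$. Hence
$$k=\tfrac12(a(x)+a(y))-q\in\mathfrak A .$$
On the range of the central projection $(1_F)_{\bar y\ot x}$ of $\End(\bar y\ot x)$, we have $u=v$, so $k=0$. On its complement, $k+k^*=\Delta^p$ is strictly positive by \eqref{twopoint}, so $k$ is invertible. The family $(1_F)_{\bar y\ot x}$ is therefore a polynomial in $k$ and belongs to $\mathfrak A$. By \eqref{SFT}, its Fourier transform is $\Pi T_{1_F}\Pi=T_{1_F}\Pi$, whose range is $O_{2r}$.

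By \eqref{frob}, $\Theta_{\zeta_i}T_{1_F}=|F|\Theta_{\zeta_i}$. So $V$ is an equivariant quotient of copies of $O_r$, and $O_r$ generates $\mathscr T$. In a fusion category, tensor powers of a generator contain every simple object. Hence $Y$ is the sum of the subobjects $\phi(O_r^{\ot j})$, over all $j$ and all $F$-equivariant $\phi:Z^{\ot j}\to Z$. The vector $\hat1_F$ lies in $O_r$. By \eqref{frob}, $\phi(O_r^{\ot j})\subset\pi(O_r^{\ot(j+1)})$ for a central $\pi$.

For $x\in P_r$ we have $\sigma_x(x\ot O_r)\subset O_{2r}\ot x$. Since $\pi$ is central,
$$\sigma_x\big(x\ot\pi(O_r^{\ot(j+1)})\big)\subset\pi(O_{2r}^{\ot(j+1)})\ot x\subset Y\ot x .$$
Thus $\sigma_x(x\ot Y)=Y\ot x$ for $x\in P_r$, and then for all $x\in D_1$. As an object of $\C$, $Y$ generates $N$, so $xN=Nx$. Moreover $\hat1_F^x$ takes values in $Y\ot x$, which means that $T_{1_F}(x\ot\bar x)\subset Y$.
\end{proof}

It follows that $E=NF$ is a fusion subcategory. By an isomorphism of double coset hypergroups we mean a bijection of the double cosets which preserves the convolution of their uniform probability measures. It preserves products, inverses and ratios of sizes.

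\begin{proposition}\label{classical}
There are finite groups $H\leq\Gamma$ such that $\Rep\Gamma$ is a braided fusion subcategory of $\ZZ(D_1)$ and $E\backslash D_1/E\cong H\backslash\Gamma/H$.
\end{proposition}
\begin{proof}
The object $Z_{D_1}$ is the canonical algebra of $D_1$. The operator $|E|^{-1}T_{1_E}$ on it is a biprojection, and its range $\mathcal A$ is a connected commutative separable algebra in $\ZZ(D_1)$, see \cite[Theorem 4.10]{DMNO}. Since $\mathcal A\subset T_{1_F}(Z_{D_1})$, the simple summands of $\mathcal A$ lie in $N\subset E$.

The vector $\hat1_E$ is $E$-equivariant, so its cocycle vanishes on $\mathcal A$. By \eqref{nat}, this says that $(c-c^*)(1_{\mathcal A}\ot\hat1_E)=0$. By the uniqueness in Frobenius reciprocity, the central morphism $(c-c^*)(1_{\mathcal A}\ot T_{1_E})$ vanishes on $\mathcal A\ot Z_{D_1}$. Hence $c^2=1$ on $\mathcal A\ot\mathcal A$. So $\mathcal A$ generates a symmetric fusion category with trivial twist, which is $\Rep\Gamma$ by Theorem \ref{DR}. In it, $\mathcal A$ is the algebra of functions on a transitive set $\Gamma/H$.

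The central endomorphisms of $\mathcal A$ are spanned by the $T_f$ with $f$ constant on double cosets of $E$ in $D_1$. By \eqref{SFT}, the minimal idempotents for the product $\mu(\cdot\ot\cdot)\mu^*$ correspond to these double cosets. In $\Rep\Gamma$ they correspond to the double cosets of $H$. Normalize each of them to fix the unit of $\mathcal A$. In both descriptions it becomes the convolution by a uniform probability measure. This gives the isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose the theorem fails for some $K$ and $R$. Take a sequence of counterexamples with $M\to\infty$ in Notation \ref{limit}. It suffices to prove the conclusions with $M=O(1)$.

For $\rho\leq r$, let $\widetilde P_\rho\subset\Gamma$ correspond to $EP_\rho E=NP_\rho$. These sets are symmetric, and $\widetilde P_\rho\widetilde P_{\rho'}\subset\widetilde P_{\rho+\rho'}$ when $\rho+\rho'\leq r$. By Lemma \ref{ruzsa}(2), $|NP_r||P_\rho|\leq|NP_\rho||P_{2r}|$. So Lemma \ref{balls} gives $\#\widetilde P_r=O(\#\widetilde P_\rho)$ for each constant $\rho>0$.

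In particular $X=\widetilde P_{r/8}$ satisfies $\#X^5=O(\#X)$. By Ruzsa's covering lemma, $X^2$ is an $O(1)$-approximate group. Theorem \ref{BGT} gives $\Gamma_0\lhd\Gamma_1$ with $\Gamma_0\subset\widetilde P_r$, and $X$ is covered by a constant number $j$ of left cosets of $\Gamma_1$.

Let $\rho=r/8j$ and $P=P_\rho$. The subcategory $D$ generated by $P$ contains $E$, and corresponds to the subgroup $\Gamma'$ generated by $\widetilde P_\rho$. The sets $\widetilde P_\rho^{\,i}\Gamma_1$, $0\leq i\leq j$, increase and consist of at most $j$ cosets. Two consecutive ones coincide, so $[\Gamma':\Gamma'\cap\Gamma_1]\leq j$. Replace $\Gamma$, $\Gamma_1$ and $\Gamma_0$ by their intersections with $\Gamma'$. A subgroup of a nilpotent group of bounded rank and step again has bounded rank and step. This proves (3).

The control of $A$ and the bound on $|P^3|$ follow from Lemma \ref{balls}. Statement (1) holds as $F=P_0$. Statement (2) follows from Propositions \ref{lie} and \ref{normal}, since $d_V\leq4d$ and $\ell(V)\to0$.
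\end{proof}

\section{Concluding Remarks}\label{Sec:Remarks}
\subsection{A comparison with groups}
If $I$ is a group, then $Z$ is a multiple of the unit object and $N$ is trivial. In general, $W$ plays the role of the tangent space of a Lie model. It is an object of $\C$, and so it generates a subcategory of its own. This is the origin of the layer $N$.

\subsection{Applications}\label{Sec:App}
In both proofs we take a sequence of counterexamples with $M\to\infty$ and use the notation of \S\ref{Sec:Lie} and \S\ref{Sec:Inverse}.

\begin{proof}[Proof of Theorem \ref{main3}]
We have $|P|\to\infty$ and $|I|/|P|\to\infty$. So $D=I$ and $F$ is trivial. If $N$ is trivial, then $Z$ is a multiple of $\one$ by Proposition \ref{normal}. Then $I$ is a group, of prime order by simplicity.

Otherwise the group $G$ of Proposition \ref{lie} is non-trivial. The representations of its component group give a fusion subcategory of bounded size. This must be trivial, so $G$ is connected. If $G$ is a torus, then $\C$ has a non-trivial invertible object, and again $I$ is a group. If not, $G$ has a simple quotient of adjoint type and of dimension at most $(4d)^2$. Its adjoint representation corresponds to a non-trivial simple object of $\C$. This object generates $\C$ and satisfies (2). Each case contradicts the choice of the sequence.
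\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
By \cite{NS}, the exponent is the order of the twist of the center, and the exponent of a fusion subcategory divides $e$. So double braidings in $\ZZ(\C)$ and $\ZZ(D_1)$ have order dividing $e$.

Suppose $h=\ell(W)>0$. By \eqref{nat}, $b^i_Zp=(c^2-1)(\zeta_i\ot p)$, so $\sum_{j=0}^{e-1}c^{2j}b_Z^ip=0$. By Proposition \ref{symmetric}, $(p\ot p)c^{2j}=p\ot p+o(1)$. Hence $\|pb_W\|=o(h)$, which is impossible for a chart. Thus $h=0$ and $E=F$.

The category $\ZZ(D_1)$ is non-degenerate and contains $\Rep\Gamma$, for the group $\Gamma$ of Proposition \ref{classical}. So it is the equivariantization of a faithfully graded braided $\Gamma$-crossed category \cite[\S4.4]{DGNO}. The double braiding of a representation with an object of degree $g$ is the action of $g$. Therefore $g^e=1$ for all $g\in\Gamma$. The nilpotent group in Theorem \ref{main2}(3) then has bounded order, so $|D|=O(|EPE|)=O(|P|)$. By Lemma \ref{ruzsa}(2), $|DsA|\leq|D||PsA|/|P|=O(|A|)$.

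It remains to remove $s$. Let $f=1_{\bar sD}$ and $\eta'=1_D/|D|$, so that $f*\eta'=f$. Let $\ell'$ be the length function of $\hat f/\|f\|_2$, and $\chi$ the indicator function of $\overline A\bar sD$. Then $Q'=\Pi_\chi T_{\eta'}^2\Pi_\chi$ has bounded trace. As in Lemma \ref{squeeze}, $\ell'^2=\Delta^{Q'}$ for $x,y\in\overline A$. By Corollary \ref{pigeon}, $|A|=O(|\{\ell'\leq\rho\}|)$ for each constant $\rho>0$.

The function $f$ takes only the values $0$ and $1$. By \eqref{lip} and \eqref{dirichlet}, $\ell'(x)\leq\rho$ forces $\ell'(x)=0$ when $\rho$ is small. So the fusion subcategory $D'=\{\ell'=0\}$ satisfies $|A|=O(|D'|)$ and $D'\bar sD=\bar sD$. Hence
$$|D'A|\leq|DsD'A|=|DsA|=O(|A|).$$
Distinct cosets $D'a$ are disjoint and have size at least $|D'|$, so $A$ meets $O(1)$ of them. This contradicts the choice of the sequence.
\end{proof}

\subsection{Questions}
Our results leave three points open.

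(1) We identify $N$ only up to a prescribed depth. For large $R$, must a category in Theorem \ref{main3}(2) come from a quantum group at a root of unity?

(2) The constants in Theorems \ref{main2}, \ref{main3} and \ref{main4} come from a limit argument. How do they depend on $K$?

(3) Theorem \ref{gauss} uses the braiding of the center. Is there an inverse sum set theorem for the 2-box projections of an arbitrary irreducible subfactor?

\begin{thebibliography}{99}
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).
\bibitem{Con} \emph{Convex models and quantitative structures of approximate groups}, arXiv:2612.50744.
\bibitem{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).
\bibitem{DGS} P. Delsarte, J. M. Goethals and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata 6 (1977).
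\bibitem{DR} S. Doplicher and J. E. Roberts, \emph{A new duality theory for compact groups}, Invent. Math. 98 (1989).
\bibitem{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. 16 (2010).
\bibitem{GNN} S. Gelaki, D. Naidu and D. Nikshych, \emph{Centers of graded fusion categories}, Algebra Number Theory 3 (2009).
\bibitem{GR} B. Green and I. Z. Ruzsa, \emph{Freiman's theorem in an arbitrary abelian group}, J. London Math. Soc. 75 (2007).
\bibitem{Gup} A. Gupta, \emph{The quantitative structure of approximate groups}, arXiv:2612.19666.
\bibitem{Hru} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. 25 (2012).
\bibitem{Izu} M. Izumi, \emph{The structure of sectors associated with Longo--Rehren inclusions I}, Comm. Math. Phys. 213 (2000).
\bibitem{JLW} C. Jiang, Z. Liu and J. Wu, \emph{Block maps and Fourier analysis}, Sci. China Math. 62 (2019).
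\bibitem{Kle} B. Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010).
\bibitem{LST} M. Larsen, A. Shalev and P. H. Tiep, \emph{Representations and tensor product growth}, arXiv:2104.11716.
\bibitem{Mug} M. M\"uger, \emph{From subfactors to categories and topology II}, J. Pure Appl. Algebra 180 (2003).
\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. 345 (2016).
\bibitem{NS} S.-H. Ng and P. Schauenburg, \emph{Frobenius--Schur indicators and exponents of spherical categories}, Adv. Math. 211 (2007).
\bibitem{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, \emph{Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions}, arXiv:1511.07329.
\bibitem{Tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008).
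\bibitem{TaoVu} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Tem} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, Springer, 1988.
\end{thebibliography}
\end{document}
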